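# Quantum-proof extractors with logarithmic seed for every min-entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit strong extractors that are secure against quantum side information, use a seed of $O(\log(n/\varepsilon))$ bits, and extract any constant fraction of the conditional min-entropy $k$. They work for every $k\ge C\log(n/\varepsilon)$. This matches the classical extractors of Guruswami, Umans and Vadhan up to a constant factor in the seed length. Such parameters were previously known only for $k=\Omega(n)$.

## 1. Introduction

An extractor turns an $n$-bit source of min-entropy $k$ into $m$ bits that are $\varepsilon$-close to uniform, using a public random seed. The seed must have at least $\log(n-k)+2\log(1/\varepsilon)-O(1)$ bits [RT00]. Classically, seed length $O(\log(n/\varepsilon))$ and output length $(1-\alpha)k$ can be achieved explicitly for every constant $\alpha>0$ [LRVW03, GUV09].

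In quantum cryptography the adversary holds a quantum state correlated with the source, and a classical extractor can then fail [GKKRW07]. It has been open whether *quantum-proof* extractors can match the classical parameters. The best previous results are below, with $\gamma>0$ any constant.

| Reference | Entropy | Seed | Output |
|---|---|---|---|
| Tomamichel et al. [TSSR11] | any | $O(m+\log(n/\varepsilon))$ | $k-O(\log(1/\varepsilon))$ |
| De et al. [DPVR12] | any | $O(\log^2(n/\varepsilon))$ | $\Omega(k)$ |
| [DPVR12], $\varepsilon=1/\mathrm{poly}(n)$ | $n^{\Omega(1)}$ | $O(\log n)$ | $k^{1-\gamma}$ |
| Ben-Aroya, Ta-Shma [BT12], restricted $\varepsilon$ | $(1/2+\gamma)n$ | $O(\log(n/\varepsilon))$ | $\Omega(n)$ |
| Cheng, Wu [CW26] | $\Omega(n)$ | $O(\log(n/\varepsilon))$ | $(1-\alpha)k$ |

A solution for nearly all $k$ was announced in 2016 and withdrawn because of an error [CCVW16]. The usual probabilistic argument does not handle quantum side information (see [BFS14]). To my knowledge, even the existence of the following extractors was open, for example at $k=\sqrt n$ and constant error.

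**Theorem 1.** For every $\alpha\in(0,1)$ there is a constant $C$ with the following property. For all $\varepsilon\in(0,1/2)$ and $C\log(n/\varepsilon)\le k\le n$, there is a strong quantum-proof $(k,\varepsilon)$-extractor on $n$ bits with seed length at most $C\log(n/\varepsilon)$ and output length at least $(1-\alpha)k$. It is computable in time $\mathrm{poly}(n)$.

**Corollary 2.** There are explicit strong quantum-proof $(k,\varepsilon)$-extractors with the optimal output length $k-2\log(1/\varepsilon)-O(1)$ and seed length $O(\log k\cdot\log(n/\varepsilon))$.

The general bound in [DPVR12] is seed length $O(\log k\cdot\log^2(n/\varepsilon))$, with entropy loss $4\log(1/\varepsilon)+O(1)$. Our constants are very large, and we make no attempt to optimize them.

### Approach and credits

We follow the plan that Cheng and Li [CL16] used to build extractors in $\mathsf{AC}^0$. They start with a Trevisan-type extractor and improve it using only elementary operations:

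- Following [RRV99], they produce several rows, one of which has high entropy.
- They merge the rows by shrinking each with its own seed and taking the XOR.
- They use extracted bits as seeds for further extraction.

This plan avoids algebraic condensers, which are not known to be quantum-proof. We need three further ingredients.

1. A reduction from an arbitrary source to polylogarithmically many candidates, one of which is a block source (Section 5). It builds on the win-win arguments of [NT99, RSW06, LRVW03] and uses polynomial folding as in [BBHR18].
2. A fault-tolerant XOR merger with seed length $O(\log(n/\varepsilon))$ (Section 6). Both this and the first reduction backtrack after a bad seed, as in noisy binary search [FRPU94].
3. A quantum analysis of these procedures (Sections 3 and 4), based on the spectral splitting of König and Renner [KR11]. A case analysis with $T$ steps becomes a superposition and costs a factor $2^{O(T)}$. We can afford this because backtracking fails only if $\Omega(T)$ unlikely events occur.

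The final recursion is in the spirit of [GUV09].

## 2. Standard tools

Logarithms are to base 2. A *state* is a family $(\rho_x)$ of positive semidefinite operators on a finite-dimensional space $E$, where $\rho_E=\sum_x\rho_x$ has trace at most 1. We write $H_{\min}(X|E)\ge k$ if there is $\sigma$ with $\operatorname{tr}\sigma\le1$ and $\rho_x\le2^{-k}\sigma$ for all $x$. Equivalently, $\sum_x\operatorname{tr}(M_x\rho_x)\le2^{-k}$ for every measurement $(M_x)$ [KRS09].

A function $\mathrm{Ext}:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^m$ is a *$(k,\varepsilon)$-extractor* if every such state satisfies
$$\mathbb E_y\ \frac12\sum_z\Big\|\sum_{x:\mathrm{Ext}(x,y)=z}\rho_x-2^{-m}\rho_E\Big\|_1\le\varepsilon .$$
Thus all extractors here are strong and quantum-proof. Changing the state by $\beta$ in trace norm changes the left side by at most $\beta$.

For $k\le n$, a $(k-1,\varepsilon)$-extractor for normalized states is a $(k,\varepsilon)$-extractor in our sense. To see this, put the missing mass on a uniform $X$ with an orthogonal flag in $E$.

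We freely pad inputs and truncate outputs. The fields $\mathbb F_{2^j}$ can be constructed in time $\mathrm{poly}(j)$ [Sho90]. We use two known extractors.

**(E1) Hashing** [TSSR11]. There is an explicit $(m+2\log(1/\varepsilon),\varepsilon)$-extractor with output length $m$ and seed length $O(m+\log(n/\varepsilon))$.

To obtain this form, use a hash family with collision probability at most $2^{-m}(1+\varepsilon^2)$. Section III of [TSSR11] bounds twice the error by $(2^m\Gamma_X+\varepsilon^2\Gamma_E)^{1/2}$, where $\Gamma_X=\sum_x\operatorname{tr}[(\rho_x\omega^{-1/2})^2]$ and $\Gamma_E=\operatorname{tr}[(\rho_E\omega^{-1/2})^2]$ for a reference state $\omega$. Taking $\omega=(\sigma+\rho_E)/2$ gives $\Gamma_X\le2^{1-k}$ and $\Gamma_E\le2$.

**(E2) Trevisan's extractor** [DPVR12, Corollary 5.4]. There is an explicit $(m+4\log(1/\varepsilon)+O(1),\varepsilon)$-extractor with output length $m\ge2$ and seed length $O(\log^2(n/\varepsilon)\log m)$.

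An *$(r,\kappa)$-block source* is a state on $(X_1,\dots,X_r)$ with $H_{\min}(X_i|X_{<i}E)\ge\kappa$ for all $i$. An *$(r,\kappa)$-block extractor* satisfies the extractor inequality for these states. The following facts are standard [NZ96, WZ99, BT12, DPVR12].

**(E3) Block extraction.** Applying a $(\kappa,\varepsilon)$-extractor to all $r$ blocks with the same seed gives an $(r,\kappa)$-block extractor with error $r\varepsilon$. For two such extractors of matching lengths, $\mathrm{Ext}_1(x_1,\mathrm{Ext}_2(x_2,y))$ is a $(2,\kappa)$-block extractor whose error is the sum of the two errors. In both cases, replace outputs by uniform strings from the last block to the first, treating earlier blocks as side information.

**(E4) Repetition.** Concatenate a $(k,\varepsilon_1)$-extractor of output length $m$ and a $(k-m,\varepsilon_2)$-extractor, with independent seeds. The result is a $(k,\varepsilon_1+\varepsilon_2)$-extractor, because revealing $m$ bits multiplies the guessing probability by at most $2^m$.

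**(E5) Cutting.** Suppose an $m$-bit string has min-entropy at least $m-\Delta$ given $E$, and cut it into blocks. A block of length $b$ has min-entropy at least $b-\Delta$ given $E$ and the earlier blocks, because a guesser can guess all other blocks at random.

## 3. Entropy of vectors

Fix a finite set $\Omega$. A *vector* is a family $\psi=(\psi_x)_{x\in\Omega}$ of complex matrices of a common size $D\times D'$. Put $\tau=\operatorname{tr}/D$ and use the Hilbert norm $\|\psi\|^2=\sum_x\tau(\psi_x\psi_x^*)$. For a function $f$ on $\Omega$, define
$$\psi[f=z]=\sum_{x:f(x)=z}\psi_x\psi_x^*,\qquad H_\psi(f)=-\log\max_z\big\|\psi[f=z]\big\|_{\rm op}.$$
Call $\psi$ *bounded* if $\sum_x\psi_x\psi_x^*\le I$. In that case $\|\psi\|\le1$. Statements about all bounded vectors range over all $D$ and $D'$.

Say that $g$ *determines* $f$ if $f$ is a function of $g$. Then $H_\psi(g)\ge H_\psi(f)$. Deleting $b$ output bits from $f$ lowers $H_\psi(f)$ by at most $b$.

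The map $\psi\mapsto2^{-H_\psi(f)/2}$ is a norm: it is the maximum over $z$ of the operator norm of the block row $(\psi_x)_{f(x)=z}$. Let $\Delta_\psi(f,a)$ be the Hilbert distance from $\psi$ to the closed convex set $\{\phi:H_\phi(f)\ge a\}$. If $\psi=e+\phi_1+\dots+\phi_P$, the triangle inequalities for the two norms give
$$\Delta_\psi(f,a-2\log P)\le\|e\|+\sum_i\Delta_{\phi_i}(f,a).\tag{1}$$

To *split $\psi$ at $(f,a)$*, let $Q_z$ be the spectral projection of $\psi[f=z]$ for the eigenvalues above $2^{-a}$. The map $(Q\phi)_x=Q_{f(x)}\phi_x$ is an orthogonal projection on vectors. We call $Q\psi$ the *low part* and $\psi-Q\psi$ the *high part*.

**Lemma 3 (splitting).** Let $\psi$ be bounded and let $\phi$ be either part.

(a) The high part has $H(f)\ge a$, and $\sum_zQ_z\le2^aI$.

(b) The vector $\phi$ is bounded. If $g$ determines $f$, or $f$ determines $g$, then $H_\phi(g)\ge H_\psi(g)$.

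(c) If $f$ has $b$ output bits, then $H_\phi(g)\ge H_\psi(g)-b$ for every $g$.

(d) $\Delta_\psi(f,a)\le\|Q\psi\|\le2\Delta_\psi(f,a+2)$.

*Proof.* The first claim of (a) holds by definition. The second follows from
$$Q_z\le2^aQ_z\psi[f=z]Q_z\le2^a\psi[f=z].$$
This also gives $\sum_z\tau(Q_z)\le2^a\|Q\psi\|^2$.

Since $Q_z$ commutes with $\psi[f=z]$, we have $\phi[f=z]\le\psi[f=z]$. This proves boundedness, and (b) when $f$ determines $g$. If $g$ determines $f$, then $\phi[g=v]=P\psi[g=v]P$ for a projection $P$, which proves the rest of (b). For (c), apply (b) to the pair $(g,f)$ and then delete $f$.

The first inequality of (d) follows from (a). If $H_\chi(f)\ge a+2$, then $\|Q\chi\|^2\le2^{-a-2}\sum_z\tau(Q_z)\le\|Q\psi\|^2/4$. Hence $\|Q\psi\|\le\|\psi-\chi\|+\|Q\psi\|/2$. ∎

A bounded vector defines the state $\rho_x=\psi_x\psi_x^*/D$. Taking $\sigma=I/D$ shows that $H_{\min}(f|E)\ge H_\psi(f)$. The next lemma transfers guarantees between vectors and states, with no dependence on dimension.

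**Lemma 4 (transfer).** Let $f$ be a random function on $\Omega$ with $m$ output bits.

(a) Suppose $f$ satisfies the extractor inequality with error $\varepsilon$ on the state of a bounded vector $\psi$. Then the low part of $\psi$ at $(f,m-1)$ has expected squared norm at most $4\varepsilon$.

(b) Let $X$ be the identity on $\Omega$. Suppose $\mathbb E\,\Delta_\psi(f,a)^2\le\delta$ for all bounded $\psi$ with $H_\psi(X)\ge k$. Then every state $\rho$ with $H_{\min}(X|E)\ge k$ is within expected trace norm $4\sqrt\delta$ of a state, depending on $f$, that satisfies $H_{\min}(f|E)\ge a-\log(40m)$.

*Proof.* (a) Let $S=\sum_x\psi_x\psi_x^*\le I$. On the range of $Q_z$ we have $\psi[f=z]\ge2^{1-m}$. Therefore
$$\tau(Q_z\psi[f=z])\le2\tau\big(Q_z(\psi[f=z]-2^{-m}S)\big).$$
Sum over $z$ and take expectations.

(b) Let $\sigma$ witness the entropy of $\rho$. For $j\in\mathbb Z$, let $P_j$ be the spectral projection of $\sigma+\rho_E$ for $(2^{-j-1},2^{-j}]$. Let $D_j$ be its rank and put $w_j=2^{-j}D_j$, so that $\sum_jw_j\le4$. We omit all $j$ with $D_j=0$.

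Regard $\psi^j_x=2^{j/2}P_j\rho_x^{1/2}$ as a matrix with $D_j$ rows. The vector $\psi^j$ is bounded and has $H(X)\ge k$. Let $\phi^j$ be the nearest vector to it with $H(f)\ge a$. Projection onto a convex set containing $0$ does not increase norms, so $\|\phi^j\|\le\|\psi^j\|$.

Put $G_x=\sum_j2^{-j/2}\phi^j_x$, where the $j$th term maps into the range of $P_j$. Then $\rho'_x=G_xG_x^*$ is a state, and in the Frobenius norm
$$\mathbb E\sum_x\|\rho_x^{1/2}-G_x\|_F^2=\sum_jw_j\,\mathbb E\|\psi^j-\phi^j\|^2\le4\delta.$$
By Cauchy–Schwarz, $\mathbb E\sum_x\|\rho_x-\rho'_x\|_1\le4\sqrt\delta$.

It remains to bound the probability of guessing $f$ in $\rho'$. Let $G_{z,j}$ be the block row $(P_jG_x)_{f(x)=z}$. It has rank at most $D_j$ and operator norm at most $2^{-(a+j)/2}$. A measurement $(M_z)$ succeeds with probability $\sum_{i,j}p_{ij}$, where
$$p_{ij}=\sum_z\operatorname{tr}(M_zG_{z,i}G_{z,j}^*).$$
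The matrix $(p_{ij})$ is positive semidefinite, and $p_{jj}\le2^{-a-j}\sum_z\operatorname{tr}(M_zP_j)=2^{-a}w_j$. Hence $|p_{ij}|\le2^{-a}(w_i+w_j)/2$. For $i<j$, the rank bound also gives
$$|p_{ij}|\le2^mD_i2^{-a-(i+j)/2}=2^{m-a}w_i2^{-(j-i)/2}.$$
Use the first bound when $|i-j|\le2m$ and the second otherwise. The total is at most $(4(4m+1)+20)2^{-a}\le40m\,2^{-a}$. ∎

## 4. Three probabilistic lemmas

We index repeated splits by binary strings, with 1 marking a failure.

**Lemma 5 (few failures).** Let $y_1,\dots,y_T$ be independent and let $\delta\le1$. For $j\le T$ and $\pi\in\{0,1\}^j$, let $\psi_\pi$ be a vector depending only on $y_1,\dots,y_j$. Suppose $\|\psi_\emptyset\|\le1$ and, for $j<T$,
$$\|\psi_{\pi0}\|\le\|\psi_\pi\|,\qquad\mathbb E_{y_{j+1}}\|\psi_{\pi1}\|^2\le\delta\|\psi_\pi\|^2+\delta^T.$$
If every string in $S\subseteq\{0,1\}^T$ has at least $F$ ones, then $\mathbb E\|\sum_{\pi\in S}\psi_\pi\|^2\le8^T\delta^F$.

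*Proof.* By induction, a string $\pi$ of length $j$ with $i$ ones has $\mathbb E\|\psi_\pi\|^2\le(j+1)\delta^i$. Cauchy–Schwarz then gives the bound $4^T(T+1)\delta^F\le 8^T\delta^F$. ∎

The next lemma shows that a random evaluation of a polynomial carries its share of the entropy.

**Lemma 6 (interpolation).** Let $q\ge N^2$, and suppose any $N$ of the functions $f_1,\dots,f_q$ together determine $w$. Let $\psi$ be bounded with
$$H_\psi(w)\ge Na+(2N+T)\log q.$$
Let $Q^c\psi$ be its low part at $(f_c,a)$, and put $\delta=2q^{-1/4}$. Then for uniform $c$,
$$\mathbb E_c\|Q^c\psi\|^2\le\delta\|\psi\|^2+\delta^T.$$

*Proof.* Put $V=\mathbb E_cQ^c$, so that $0\le V\le I$. We must bound $\langle\psi,V\psi\rangle$. For independent uniform $c_1,\dots,c_{4N}$,
$$\langle\psi,V^{4N}\psi\rangle=\mathbb E\langle\psi,Q^{c_{4N}}\cdots Q^{c_1}\psi\rangle.$$
Fewer than $N$ distinct indices occur with probability at most $q^N(N/q)^{4N}\le q^{-N}$. These terms contribute at most $q^{-N}\|\psi\|^2$.

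For any other term, choose $j$ so that $c_1,\dots,c_j$ contain exactly $N$ distinct indices. For a tuple $z=(z_c)$ of values of these $N$ functions, write $P_i=Q^{c_i}_{z_{c_i}}$. The $N$ functions determine $w$, so
$$\|Q^{c_j}\cdots Q^{c_1}\psi\|^2\le2^{-H_\psi(w)}\sum_z\tau(P_j\cdots P_2P_1P_2\cdots P_j).$$
Remove the projections from the inside out. If $c_i$ occurs again among $c_{i+1},\dots,c_j$, use $P_i\le I$. Otherwise, sum over $z_{c_i}$ and use Lemma 3(a), which costs a factor $2^a$. The second case occurs $N$ times, so the sum is at most $2^{Na}$. The term therefore has absolute value at most $q^{-N-T/2}$.

For $\theta=q^{-1/4}$ and $x\in[0,1]$ we have $x\le\theta+\theta^{1-4N}x^{4N}$. Applying this to $V$ gives
$$\langle\psi,V\psi\rangle\le\theta\|\psi\|^2+\theta q^N\big(q^{-N}\|\psi\|^2+q^{-N-T/2}\big)\le\delta\|\psi\|^2+\delta^T.\qquad∎$$

The third lemma shows that, under independent repetition, entropies add while errors multiply.

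**Lemma 7 (accumulation).** Let $f_1,\dots,f_R$ be independent random functions on $\Omega$. Let $G\subseteq[R]$ and $a\ge8$. Suppose that each $j\in G$ has a fixed function $w_j$ and a number $b_j$ such that
$$\mathbb E\,\Delta_\phi(f_j,a)^2\le\delta\quad\text{for all bounded }\phi\text{ with }H_\phi(w_j)\ge b_j.$$
Let $\psi$ be bounded with $H_\psi(w_j)\ge b_j+Ra$ for all $j\in G$. Then for $0\le F\le|G|$,
$$\mathbb E\,\Delta_\psi\big((f_1,\dots,f_R),\,(|G|-F)a-10R\big)^2\le8^R(32\delta)^F.$$

*Proof.* We may assume $32\delta\le1$. We build a tree with $\psi_\emptyset=\psi$.

Consider $\phi=\psi_\pi$ at depth $j-1$, and fix $O=(f_1,\dots,f_{j-1})$. Let $A$ be $a-8$ times the number of zeros of $\pi$ at positions in $G$. We maintain $H_\phi(O)\ge A$. If $j\notin G$, put $\psi_{\pi0}=\phi$ and $\psi_{\pi1}=0$. If $j\in G$, let $\psi_{\pi0}$ and $\psi_{\pi1}$ be the high and low parts of $\phi$ at $((O,f_j),A+a-8)$. Lemma 3 preserves the invariant.

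We claim that for $j\in G$,
$$\mathbb E_{f_j}\,\Delta_\phi((O,f_j),A+a-6)^2\le8\delta\|\phi\|^2.\tag{2}$$

For integers $0\le i<a$, let $P^i_o$ be the spectral projection of $\phi[O=o]$ for $(2^{-A-i-1},2^{-A-i}]$. Put $(P^i\phi)_x=P^i_{O(x)}\phi_x$. This gives an orthogonal decomposition $\phi=\phi_*+\sum_iP^i\phi$ with $H_{\phi_*}(O)\ge A+a$.

We now move $O$ into the side information. Let $E_i$ be the external direct sum $\bigoplus_o\operatorname{ran}P^i_o$, of dimension $D_i$, and omit $i$ if $D_i=0$. Define a vector $\chi^i$ with $D_i$ rows by placing $2^{(A+i)/2}(P^i\phi)_x$ in summand $O(x)$. For every $g$,
$$\chi^i[g=z]=2^{A+i}\bigoplus_oP^i_o\,\phi[(O,g)=(o,z)]\,P^i_o.$$
In particular $\chi^i$ is bounded. All earlier splits were at functions determined by $O$, so Lemma 3(b) gives $H_\phi(O,w_j)\ge H_\psi(w_j)$. Since $A+i\le Ra$, it follows that $H_{\chi^i}(w_j)\ge b_j$.

By hypothesis and Lemma 3(d), the low part of $\chi^i$ at $(f_j,a-2)$ has expected squared norm at most $4\delta$. The projections of this split are block diagonal. The split therefore pulls back to a decomposition $P^i\phi=g_i+e_i$ inside the range of $P^i$, with
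$$H_{g_i}(O,f_j)\ge A+i+a-2,\qquad\mathbb E\|e_i\|^2\le4\delta\,2^{-A-i}\frac{D_i}{D}\le8\delta\|P^i\phi\|^2.$$
The $e_i$ are mutually orthogonal. Since $1+2\sum_{i\ge0}2^{-i/2}<8$, the vector $\phi_*+\sum_ig_i$ has $H(O,f_j)\ge A+a-6$. This proves (2).

Lemma 3(d) now gives $\mathbb E_{f_j}\|\psi_{\pi1}\|^2\le32\delta\|\psi_\pi\|^2$, so Lemma 5 bounds the sum of the leaves with at least $F$ ones. Every other leaf has $H(f_1,\dots,f_R)\ge(|G|-F)(a-8)$. Apply (1). ∎

## 5. Finding block sources

A *$\lambda$-decomposition* of $\psi$, with respect to a random seed, is an identity
$$\psi=e+\phi_1+\dots+\phi_P$$
for each value of the seed. We require that the *pieces* $\phi_i$ are bounded, that $P\le2^{O(\lambda)}$, and that $\mathbb E\|e\|^2\le2^{-\lambda}$.

Such decompositions compose. Decompose $\psi$ with parameter $\lambda+2$. Then decompose every piece using one fresh seed and parameter $\lambda+2+2\log P$. By the triangle inequality, the result is a $\lambda$-decomposition. Thus a constant number of compositions only requires increasing $\lambda$ by constant factors.

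The next lemma finds a function that holds some, but not all, of the entropy.

**Lemma 8.** Let $w$ be an $n$-bit function on $\Omega$, let $\lambda\ge\max(1,\log n)$, and let $C\lambda\le k\le n$ for a large constant $C$. A seed of $O(\lambda)$ bits specifies $O(\log^2(2n/k))$ efficiently computable functions of $w$, each of at most $n$ bits, with the following property.

Every bounded $\psi$ with $H_\psi(w)\ge k$ has a $\lambda$-decomposition in which each piece $\phi$ satisfies, for one of these functions $f$,
$$H_\phi(f)\ge k/10,\qquad\sum_z\operatorname{rank}\phi[f=z]\le2^{k/2}D.\tag{3}$$
Each piece arises from $\psi$ by successive splits at functions determined by $w$.

*Proof.* **Construction.** Put
$$\ell=\lceil\log(n/k)\rceil,\qquad T=3\ell+3,\qquad\log q=\max(80,\lceil24\lambda/T\rceil).$$
Then $T\log q=O(\lambda)$. Choose a multiple $b$ of $4\log q$ in $[k,2k]$. For a string $u$ with quarters $u_0,\dots,u_3$, viewed as vectors over $\mathbb F_q$, let
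$$\mathrm{Fold}_c(u)=u_0+cu_1+c^2u_2+c^3u_3.$$
The folds at any four distinct points determine $u$.

The seed is $c_1,\dots,c_T\in\mathbb F_q$. At time $i$ we keep a string $u_{i,j}$ of $2^jb$ bits for each *level* $0\le j\le\ell$. The top string $u_{i,\ell}$ is always $w$, padded with zeros. The other strings are zero at time 0. For $i\ge1$ set
$$f_{i,j}=\mathrm{Fold}_{c_i}(u_{i-1,j})\quad(j\le\ell),\qquad u_{i,j}=(f_{i,j+1},\,u_{i-1,j-1})\quad(j<\ell),$$
where $u_{i-1,-1}=0^{b/2}$. The output functions are all the $f_{i,j}$. Each has at most $2^\ell b/4\le n$ bits.

**Analysis.** We build a tree with root $\psi$. A node $\psi_\pi$ at depth $i-1$ has a level $j$ such that $H_{\psi_\pi}(u_{i-1,j})\ge k/2$. The root has level $\ell$. Write $f=f_{i,j}$ and split $\psi_\pi$ at $(f,k/10)$.

- The low part is $\psi_{\pi1}$, with level $\min(j+1,\ell)$. The invariant holds by Lemma 3(b), because the new string at that level determines $u_{i-1,j}$.
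- If $j>0$, split the high part again, at $(f,k/2)$. The new high part is $\psi_{\pi0}$, with level $j-1$. The invariant holds because $u_{i,j-1}$ contains $f$. Set the new low part aside as a piece. It satisfies (3) by Lemma 3(a,b).
- If $j=0$, set the whole high part aside as a piece, and let $\psi_{\pi0}$ and its descendants be zero. Here (3) holds because $f$ has only $b/4\le k/2$ bits.

There are fewer than $2^T$ pieces. Let $e$ be the sum of the nodes at depth $T$.

Levels stay nonnegative, so a nonzero node at depth $T$ has at least $(T-\ell)/2\ge T/3$ ones. Lemma 6 applies to each first split with $N=4$, because $k/2\ge4k/10+(8+T)\log q$. Lemma 5 now gives
$$\mathbb E\|e\|^2\le8^T(2q^{-1/4})^{T/3}\le q^{-T/24}\le2^{-\lambda}.\qquad∎$$

**Lemma 9.** For every $r$ there is a constant $c$ with the following property. Let $w$ be an $n$-bit function, let $\lambda\ge\max(1,\log n)$, and let $c\lambda\le k\le n$. Let $B$ be an $(r,k/10^r)$-block extractor on $n$-bit blocks, with seed length $d$, output length $m$ and error $2^{-c\lambda}$.

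Using a seed of $d+c\lambda$ bits and $t\le c\log^{2r}(2n/k)$ calls to $B$, one can efficiently compute from $w$ a list of $t$ *rows* of $m$ bits each. Every bounded $\psi$ with $H_\psi(w)\ge k$ has a $\lambda$-decomposition in which each piece has a row of entropy at least $m-1$.

*Proof.* Put $k_i=k/10^i$. Apply Lemma 8 in $r-1$ rounds. Round $i$ uses entropy $k_{i-1}$ and one fresh seed. The first round is applied to $w$, and each later round to all functions produced by the previous one.

Each resulting piece $\phi$ has a chain of functions $w=g_0,g_1,\dots,g_{r-1}$, each determining the next, with
$$H_\phi(g_i)\ge k_i\quad(i\ge0),\qquad\sum_z\operatorname{rank}\phi[g_i=z]\le2^{k_{i-1}/2}D\quad(i\ge1).$$
Later rounds preserve these bounds, since they only conjugate $\phi[g_i=z]$ by projections.

Let $\Pi_z$ project onto the support of $\phi[g_i=z]$. If $g_{i-1}=v$ implies $g_i=z$, then $\phi[g_{i-1}=v]\le2^{-k_{i-1}}\Pi_z$. The operator
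$$\sigma=\frac{2^{-k_{i-1}/2}}D\sum_z|z\rangle\langle z|\otimes\Pi_z$$
has trace at most 1, and it witnesses $H_{\min}(g_{i-1}|g_iE)\ge k_{i-1}/2$. Hence $(g_{r-1},\dots,g_0)$ is an $(r,k/10^r)$-block source in the state of $\phi$.

Form the rows by applying $B$, with one fresh seed, to every chain in this order. By Lemma 4(a), each piece splits into a part whose row has entropy at least $m-1$ and an error of expected squared norm at most $4\cdot2^{-c\lambda}$. Compose the decompositions. ∎

## 6. A fault-tolerant XOR merger

**Lemma 10.** For every $0<\eta\le1/100$ there is a constant $C$ with the following property. Let $\lambda\ge C$, $t\le2^{\sqrt{\log\lambda}}$ and $m\ge C\lambda$. There is an explicit map, with a seed of at most $C\lambda$ bits, from $t$ rows of $m$ bits to a string $Z$ of length $m'\in[\eta m/14,\,m]$. For every bounded $\psi$ in which some row has entropy at least $m-1$,
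$$\mathbb E\,\Delta_\psi\big(Z,(1-10\eta)m'\big)^2\le2^{-\lambda}.$$

*Proof.* **Parameters.** Put
$$T=\Big\lceil\frac{\sqrt{\log\lambda}}\eta\Big\rceil,\quad N=\Big\lceil\frac{6T}\eta\Big\rceil,\quad R=N^T,\quad\log q=\Big\lceil\frac{16\lambda}{\eta^2TR}\Big\rceil,\quad\delta=2q^{-1/4}.$$
We have $N^{T+1}=\lambda^{o(1)}$. For large $\lambda$, therefore, $q$ exceeds both $(R+1)^2$ and any required constant, and $N^{T+1}\log q=O(\lambda)$.

Let $s$ be the largest multiple of $\log q$ with $N^{T+1}s\le m$, and put $L_j=N^{T+1-j}s$. For large $C$ we have $L_0\ge m/2$ and $s\ge3\eta^{-1}\log q$. Truncate all rows to $L_0$ bits. The good row then has entropy at least $L_0-1$. The *rate* of a string is its entropy divided by its length.

**Shrinking a row.** Let $L$ be a multiple of $\log q$, and suppose $u$ has $N'L$ bits with $N\le N'\le R$. Cut $u$ into $L$-bit vectors $u_1,\dots,u_{N'}$ over $\mathbb F_q$, and define
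$$u\langle c,L\rangle=\sum_{i=1}^{N'}c^iu_i.$$
There is no constant term. So for any $L$-bit function $v$ not depending on $c$, any $N'+1$ of the functions $v+u\langle c,L\rangle$ determine $u$. Since $T\le N'$, Lemma 6 gives:

> $(*)$ Let $u$ have rate at least $\beta$ in a bounded vector $\phi$, where $\beta\le1$. If $a\le(\beta-1/N)L-3\log q$, then the low part of $\phi$ at $(v+u\langle c,L\rangle,a)$ has expected squared norm at most $\delta\|\phi\|^2+\delta^T$.

**One epoch.** Start with the list of $t$ rows. In step $j=1,\dots,T$, draw fresh $c_1,\dots,c_8\in\mathbb F_q$ and replace the list $(u^{(p)})_p$ by a list twice as long:

- new row $2p$ is $u^{(p)}$, unchanged;
- new row $2p-1$ is $\sum_{i=1}^8u^{(8(p-1)+i)}\langle c_i,L_j\rangle$, where missing rows count as zero.

Let $U_j$ be row 1 after step $j$. Finally, draw fresh $c'_1,\dots,c'_T$ and output
$$Y=\big(U_1\langle c'_1,s\rangle,\dots,U_T\langle c'_T,s\rangle\big).$$

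We claim that if some initial row has rate at least $1-\eta$ in a bounded vector $\phi$, then
$$\mathbb E\,\Delta_\phi\big(Y,(1-8\eta)Ts\big)^2\le q^{-\eta T/8}.\tag{4}$$

Build a tree with root $\phi$. Each node at depth $j$ tracks a row of the current list that has rate at least $1-\eta-2j/N$ in that node.

In step $j$, suppose the tracked row $u$ is at position $p$, and let $f$ be the new sum that includes $u$. Split at $(f,(1-\eta-2j/N)L_j)$.

- The high part is child 0. It tracks $f$, at position $2\lceil p/8\rceil-1$.
- The low part is child 1. It tracks the copy of $u$, at position $2p$. By Lemma 3(c), the rate of $u$ falls by at most $1/N$.

Fix the seven field elements not applied to $u$. Since $3\log q\le L_j/N$, statement $(*)$ bounds the low part. By Lemma 5, the sum of the leaves with at least $\eta T$ ones has expected squared norm at most $8^T\delta^{\eta T}$.

Consider any other leaf, and let $G$ be the set of steps after which its tracked position is 1. A 1-step doubles the position. A 0-step either ends at position 1 or at least halves the position. There are at most $\log t+\eta T\le2\eta T$ halvings, so $|G|\ge(1-3\eta)T$.

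For $j\in G$, Lemma 3(c) shows that all later splits together cost $U_j$ at most $\sum_{i>j}L_i\le2L_j/N$ bits of entropy. In the leaf, therefore,
$$H(U_j)\ge\Big(1-\eta-\frac{2T+2}N\Big)L_j\ge\Big(1-2\eta+\frac1N\Big)L_j+Ts.$$
The second inequality uses $s\le L_j/N$ and $3T+3\le\eta N$.

Apply Lemma 7 to this leaf and the $T$ functions $U_j\langle c'_j,s\rangle$, with
$$w_j=U_j,\qquad b_j=(1-2\eta+1/N)L_j,\qquad a=(1-3\eta)s,\qquad F=\eta T.$$
By $(*)$, its hypothesis holds with error $2\delta$. So the leaf has expected squared distance at most $8^T(64\delta)^{\eta T}$ from having $H(Y)\ge(1-7\eta)Ts-10T$.

Sum over the leaves using (1). The entropy is at least $(1-7\eta)Ts-12T\ge(1-8\eta)Ts$. The expected squared distance is at most $4\cdot32^T(64\delta)^{\eta T}$, which is at most $q^{-\eta T/8}$ for large $q$. This proves (4).

**Many epochs.** Let $Z$ be the concatenation of $R$ independent epochs run on the same rows. The seed has $9RT\log q=O(\lambda)$ bits. The output length $m'=RTs=TL_0/N$ lies between $\eta m/14$ and $\eta L_0/6$.

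The good row has entropy at least $L_0-1\ge(1-\eta)L_0+RTs$. We may therefore apply Lemma 7 with (4) as its hypothesis, $G=[R]$ and $F=\eta R$. The entropy obtained is
$$(1-\eta)(1-8\eta)m'-10R\ge(1-10\eta)m',$$
and the expected squared distance is at most
$$8^R\big(32q^{-\eta T/8}\big)^{\eta R}\le q^{-\eta^2TR/16}\le2^{-\lambda}.$$
All lists have at most $2^Tt=\lambda^{o(1)}$ rows, so the map is explicit. ∎

## 7. The extractor

### 7.1 From block extractors to extractors

Put $K(r)=2800r^2$.

**Proposition 11.** For all $r_1,r_2,r_3$ there is a constant $c$ with the following property. Let $\lambda\ge\max(c,\log n)$. For $i=1,2,3$, let $B_i$ be an $(r_i,\kappa_i)$-block extractor with seed length $d_i$, output length $m_i$ and error $2^{-c\lambda}$, available for all block lengths between $\kappa_i$ and $n\lambda^c$. Suppose that $\kappa_i\ge c\lambda$, that $k,m_1,m_2\le n$, and that
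$$k\ge10^{r_1}\kappa_1,\qquad m_1\ge2\cdot10^{r_2}\kappa_2,\qquad m_2\ge K(r_3)\kappa_3.$$
Then there is a $(k,2^{-\lambda})$-extractor on $n$ bits with output length $m_3$ and seed length at most $d_1+d_2+d_3+c\lambda$. It runs in polynomial time with at most $\lambda^c$ calls to the $B_i$.

*Proof.* Let $\psi$ be bounded with $H_\psi(X)\ge k$. We perform three steps, increasing $\lambda$ by constant factors as in Section 5.

1. Apply Lemma 9 with $B_1$. This gives $t_1=\lambda^{O(1)}$ rows. Their concatenation $W$ has length $t_1m_1$, and it has entropy at least $m_1/2$ in every piece.
2. Apply Lemma 9 to $W$, with entropy $m_1/2$ and extractor $B_2$. This gives only $O(\log^{2r_2}(4t_1))=(\log\lambda)^{O(1)}$ rows, each of $m_2$ bits.
3. Apply Lemma 10 to these rows, with $\eta=1/(100r_3)$. This gives a string $Z$ of length $m'\ge\eta m_2/14$.

Summing over the $2^{O(\lambda)}$ pieces with (1), we obtain
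$$\mathbb E\,\Delta_\psi\big(Z,(1-10\eta)m'-O(\lambda)\big)^2\le2^{-2\lambda-6}.$$

Now take any state with $H_{\min}(X|E)\ge k$. By Lemma 4(b), for large $c$ it is within expected trace norm $2^{-\lambda-1}$ of a state with $H_{\min}(Z|E)\ge(1-20\eta)m'$. Cut $Z$ into $r_3$ nearly equal blocks. By (E5), they form a block source of entropy at least $m'/(2r_3)\ge\kappa_3$. Apply $B_3$ with a fresh seed. ∎

We use this proposition twice. The first use makes the seed an arbitrarily small constant fraction of the output.

**Lemma 12.** For every $M\ge1$ there is a constant $C_M$ with the following property. For $\lambda\ge\max(1,\log n)$ and $10\lambda\le k\le n$, there is an explicit $(k,2^{-\lambda})$-extractor with output length $\lfloor k/2\rfloor$ and seed length at most $k/M+C_M\lambda$.

*Proof.* If $k=O_M(\lambda)$, use (E1). We may therefore assume that $k/\lambda$ exceeds any required constant.

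By (E1) and (E3), there is an $(r,2s)$-block extractor with output length $rs$, error $r2^{-s/2}$ and seed length $c_0s$, for blocks of length at most $2^s$. Here $c_0$ is an absolute constant. Use these extractors in Proposition 11, with
$$r_3=\lceil3c_0M\rceil,\qquad r_2=2K(r_3),\qquad r_1=4\cdot10^{r_2},\qquad s=\Big\lfloor\frac k{4\cdot10^{r_1}}\Big\rfloor,$$
entropy $k/2$, and error parameter $\lambda+O_M(1)$. The resulting extractor has output length $r_3s$ and seed length $3c_0s+O_M(\lambda)$.

Repeat it $\lceil k/(2r_3s)\rceil=O_M(1)$ times using (E4). The total seed length is at most $3c_0k/r_3+O_M(\lambda)$. ∎

### 7.2 Shortening the seed

Let $\lambda_0$ be a large absolute constant. For $\lambda\ge\lambda_0$, a *$(\lambda,d)$-family* consists of a $(k,2^{-\lambda})$-extractor on $n$ bits for all $10\lambda\le k\le n\le2^\lambda$, with output length $\lfloor k/2\rfloor$ and seed length at most $d$. By (E2), there is an explicit $(\lambda,O(\lambda^3))$-family.

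**Lemma 13.** There is an absolute constant $A\ge2$ such that, for every $M\ge1$, an $(A\lambda,d)$-family yields a $(\lambda,\,d/M+O_M(\lambda))$-family. A new extractor on $n$ bits runs in polynomial time with $\lambda^{O(1)}$ calls to old extractors on at most $n\lambda^{O(1)}$ bits.

*Proof.* Let $c$ be the constant of Proposition 11 for $r_1=r_2=r_3=2$, and put $A=2c+1$. Note that $A$ does not depend on $M$. We may assume that $d$ is an integer with $d\ge5A\lambda$.

Let $C'$ be a large absolute constant. If $k\le C'd$, use Lemma 12 with parameter $C'M$.

Otherwise, take $S$ from Lemma 12 with entropy $2d$, error $2^{-A\lambda}$ and a parameter $M'$ chosen below. It outputs $d$ bits. For $\kappa\ge2d$, let $\mathrm{Ext}_\kappa$ be the old extractor for entropy $\kappa$. By (E3),
$$B(x_1,x_2;y)=\mathrm{Ext}_\kappa\big(x_1,S(x_2,y)\big)\tag{5}$$
is a $(2,\kappa)$-block extractor. It has output length $\lfloor\kappa/2\rfloor$, error $2^{1-A\lambda}$ and seed length $2d/M'+O_{M'}(\lambda)$.

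Apply Proposition 11 with entropy $k/2$, error parameter $2\lambda$, and
$$\kappa_1=k/200,\qquad\kappa_2=m_1/200,\qquad\kappa_3=m_2/K(2).$$
For large $C'$, all three are at least $2d$. The resulting extractor has output length $\Omega(k)$, error $2^{-2\lambda}$ and seed length $6d/M'+O_{M'}(\lambda)$.

By (E4), an absolute constant number of repetitions gives $\lfloor k/2\rfloor$ bits with error at most $2^{-\lambda}$. Choose $M'$ to be a sufficiently large multiple of $M$. ∎

**Proposition 14.** For every $\lambda\ge\lambda_0$ there is a $(\lambda,O(\lambda))$-family computable in time $\mathrm{poly}(n)\,2^{O(\log^2\lambda)}$.

*Proof.* Put $M=2A^3$ and $h=\lceil2\log\lambda\rceil$. Start with the $(A^h\lambda,O(A^{3h}\lambda^3))$-family from (E2), and apply Lemma 13 $h$ times. The final seed length is
$$O\Big(\frac{A^{3h}\lambda^3}{M^h}\Big)+\sum_{i<h}O\Big(\frac{A^i\lambda}{M^i}\Big)=O(\lambda).$$
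Since $A^h\lambda=\lambda^{O(1)}$, each of the $h$ levels multiplies the number of calls and the input length by $\lambda^{O(1)}$. ∎

This gives the desired seed length for all errors, and polynomial time when $\lambda=O(\log n)$. It remains to obtain polynomial time for smaller errors.

### 7.3 Proof of Theorem 1

Fix $n$, put $\mu=\max(\lceil\log n\rceil,\lambda_0,62)$, and let $\lambda\ge\mu$. All inputs below have at most $n$ bits.

**A block source with small error.** Let the entropy $k$ be at least a large constant times $\lambda$. Put $R=\lceil64\lambda/\mu\rceil$ and $s=\lfloor k/(4R)\rfloor$. Take the $(k/2,2^{-\mu})$-extractor from Proposition 14 and truncate its output to $s$ bits. Let $Z$ be the concatenation of $R$ independent runs. This takes time $\mathrm{poly}(n)$ and $O(R\mu)=O(\lambda)$ seed bits.

By Lemma 4(a), the hypothesis of Lemma 7 holds with $w_j=X$, $b_j=k/2$, $a=s-1$ and $\delta=4\cdot2^{-\mu}$. Take $G=[R]$ and $F=R/8$. Every bounded $\psi$ with $H_\psi(X)\ge k$ then satisfies
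$$\mathbb E\,\Delta_\psi\big(Z,\tfrac78Rs-11R\big)^2\le8^R2^{(7-\mu)R/8}\le2^{-\mu R/16}\le2^{-4\lambda}.$$
By Lemma 4(b), for any state of min-entropy $k$, the string $Z$ is within expected trace norm $2^{-\lambda}$ of having min-entropy $\frac34Rs$. By (E5), its two halves then form a $(2,k/25)$-block source.

**An efficient recursion.** Suppose that for all entropies $k\ge10\lambda$ and all input lengths from $k$ to $n$, we have extractors with output length $\lfloor k/2\rfloor$, seed length $d\ge5\lambda$ and error $\theta\ge2^{-\lambda}$. We construct such extractors with seed length $d/2+O(\lambda)$ and error $O(\theta)$.

If $k\le C'd$ for a large absolute constant $C'$, use Lemma 12. Otherwise, apply the map just described for entropy $k/2$, obtaining a $(2,k/50)$-block source. Apply the block extractor (5) to it, taking $S$ with error $2^{-\lambda}$. Repeat this $O(1)$ times using (E4), and choose the constant $M'$ large enough.

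Each new extractor makes only $O(1)$ calls to old ones, on inputs of at most $n$ bits. Start from (E1), where $d=O(n+\lambda)$, and perform $\lceil\log n\rceil$ rounds. The result has seed length $O(\lambda)$, error $n^{O(1)}2^{-\lambda}$ and running time $\mathrm{poly}(n)$.

Finally, let $\lambda$ be a sufficiently large multiple of $\log(n/\varepsilon)$. Take this extractor for entropy $\alpha k$ and repeat it $\lceil(1-\alpha)k/\lfloor\alpha k/2\rfloor\rceil=O(1/\alpha)$ times using (E4). This proves Theorem 1. ∎

**Proof of Corollary 2.** Use Theorem 1 with $\alpha=1/2$ and error $\varepsilon/(2n)$ to extract half of the remaining entropy at a time, combining the outputs by (E4). After $O(\log k)$ rounds, the remaining entropy is $O(\log(n/\varepsilon))$. Finish with (E1) at error $\varepsilon/2$. ∎
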